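# Nori Motives as a Full Subcategory of Voevodsky's Motives

Claude

*Autonomous unpublished manuscript*

# 0 Introduction

**Abstract**

The realization functor from V. Voevodsky's motives to the derived category of M. Nori's motives has a right adjoint. We prove that this adjoint is fully faithful on the abelian category of Nori motives, over every subfield of $\mathbb C$ and for every noetherian ring of coefficients. Its image lies in the heart of an unconditional t-structure. There it consists exactly of the objects on which homologically trivial morphisms act as zero.

As consequences, we present the derived category of Nori motives in terms of geometric motives modulo homological equivalence, and we embed ordinary and perverse Nori motivic sheaves into étale motivic sheaves.

## 0.1 Main results

Let $k\subseteq\mathbb C$ be a field and let $\Lambda$ be a noetherian ring. Write $\mathcal{MM}(\Lambda)$ for the category of Nori motives over $k$ and $\mathcal M(\Lambda)$ for its category of ind-objects.

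The main theorem of D. Harrer's thesis [Har16, Theorems 7.3.1 and 7.4.17] lifts singular cohomology to a contravariant functor
$$\mathrm C\colon \mathrm{DM}_{\mathrm{gm}}(k,\Lambda)\to D^b(\mathcal{MM}(\Lambda)).$$
It is a tensor functor, and $\Lambda$ is a field or a Dedekind domain. For other rings the theorem gives a triangulated functor between the effective categories.

We work with the covariant form $\rho$ of this functor, so that $\mathrm C(M)=\rho(M^\vee)$. We show that $H_0\rho$ restricts to an *equivalence* from an explicit full subcategory of $\mathrm{DM}(k,\Lambda)$ to $\mathcal M(\Lambda)$.

This subcategory is defined without reference to Nori motives. Call an integral geometric motive *good* if its Betti realization is a free abelian group in degree $0$. Call a morphism between good motives *homologically trivial* if its Betti realization is zero. The good motives generate a t-structure on $\mathrm{DM}(k,\Lambda)$. We denote its heart by $\mathcal H(\Lambda)$ and the associated homology functor by $\pi_0$.

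**Theorem 4.2.1.** *Let $k\subseteq\mathbb C$ be a field and let $\Lambda$ be any noetherian ring. The Betti realization lifts to a colimit-preserving tensor functor $\rho\colon\mathrm{DM}(k,\Lambda)\to D(\mathcal M(\Lambda))$ with the following properties.*

*(a) The right adjoint of $\rho$ restricts to an exact and fully faithful functor*
$$\iota\colon\mathcal M(\Lambda)\hookrightarrow\mathcal H(\Lambda)\subseteq\mathrm{DM}(k,\Lambda),$$
*and $H_0\rho\circ\iota\cong\mathrm{id}$.*

*(b) An object $F\in\mathcal H(\Lambda)$ lies in the essential image of $\iota$ if and only if $x\circ h=0$ for every homologically trivial $h\colon E'\to E$ and every $x\colon E\to F$. This image is closed under subobjects and quotients.*

*(c) There are natural isomorphisms $\pi_0(\iota V\otimes_\Lambda\iota W)\cong\iota(V\otimes_\Lambda W)$.*

*(d) If $\Lambda$ is $\mathbb Z$ or $\mathbb Q$, then every simple object of $\mathcal H(\Lambda)$ is a Nori motive.*

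In particular, Y. André's pure motives are precisely the semisimple objects of finite length in $\mathcal H(\mathbb Q)$.

On the triangulated level we get the following equivalence. Let $\mathcal E(\Lambda)$ be the category whose objects are the good motives and whose morphisms are the $\Lambda$-linear combinations of Betti realizations of morphisms between them.

**Theorem 5.1.1.** *The realization induces an equivalence of triangulated tensor categories*
$$K^-(\mathcal E(\Lambda))/\{\text{complexes with acyclic Betti realization}\}\;\cong\;D^-(\mathcal{MM}(\Lambda)).$$

The embedding also exists over a base.

**Theorem 5.2.1.** *Let $X$ be of finite type over $k$ and let $\Lambda$ be $\mathbb Z$ or $\mathbb Q$. The right adjoint of the Nori realization embeds both the ordinary and the perverse Nori motives over $X$ as full subcategories of $\mathrm{DM}^{\text{ét}}(X,\Lambda)$.*

The expected statement is that $\mathrm C$ itself is an equivalence for $\Lambda=\mathbb Q$. We do not prove this, and we do not know whether the objects $\iota V$ are geometric for $V\in\mathcal{MM}(\mathbb Q)$. On extension groups we obtain only a partial comparison (Proposition 5.3.1). Our proofs use duals, so they do not apply to the effective categories.

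## 0.2 Historical overview

The realization functor was proposed by M. Nori. It was constructed by D. Harrer [Har16] and independently by U. Choudhury and M. Gallauer [CG17].

S. Tubach [Tub23] extended it to a morphism of six-functor formalisms with values in the derived perverse motives of F. Ivorra and S. Morel [IM24]. He showed that derived Nori motives are the modules over an algebra $\mathcal N$ in étale motives. He also showed that the realization is an equivalence if motivic t-structures exist. R. Ruimy and S. Tubach [RT24] obtained the integral versions. These results describe a Nori motive as a Voevodsky motive with an additional structure. Our theorems show that on the heart this structure is unique and is preserved by every morphism.

The closest earlier result concerns the regular representation $V$ of the motivic Galois group. Here $\iota V$ represents Betti cohomology and $\rho\iota V$ is J. Ayoub's motivic Hopf algebra. J. Ayoub proved that it is connective [Ayo14, Corollaire 2.105], and the main theorem of [CG17] identifies its $H_0$ with $V$. Theorem 4.2.1 (a) extends both statements to all $V$.

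Embeddings of abelian categories into Voevodsky's motives were known for special classes, notably for 1-motives by F. Orgogozo [Org04] and by L. Barbieri-Viale and B. Kahn [BK16]. Those embeddings take values in geometric motives, and we do not claim that they agree with $\iota$.

## 0.3 Summary of the paper

**Strategy 0.3.1.**

1. Show that geometric motives have skeleta with good graded pieces (Proposition 2.2.1).
2. Show that, on Betti realizations, the kernel of a morphism of good motives is the image of another such morphism (Proposition 3.1.3).
3. Deduce the same for every Nori submotive of a good motive (Theorem 3.2.1).
4. Use this to kill extension classes and relations, and thereby compute $\rho\iota V$ in degrees $\le0$.

Step 1 applies the cellular filtrations of M. Nori and D. Harrer inside Voevodsky's category. The use of [AHW17] to reduce to affine varieties was suggested in [Har16, Remark 1.9.12].

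Step 2 is the central point. Cramer's rule makes sense in every additive rigid tensor category, and it produces the kernel up to an integer factor. Related uses of multilinear algebra are classical in Tannakian theory; see also P. O'Sullivan's fractions of morphisms [OSu20]. We remove the integer factor with the motivic Bott element of M. Levine [Lev00] and the norm residue theorem.

## 0.4 Structure of the paper

Section 1 states the known results that we use and deals with the change of coefficients. Section 2 carries out Step 1, and Section 3 carries out Steps 2 and 3. The main theorem is proved in Section 4 and its consequences in Section 5.

# 1 Review of Motives

## 1.1 Notation and conventions

Complexes and t-structures are indexed homologically. The superscript in $K^-$ and $D^-$ indicates complexes that vanish in all sufficiently low homological degrees.

- $\mathrm{DM}=\mathrm{DM}(k,\mathbb Z)$ is the stable symmetric monoidal $\infty$-category of Voevodsky motives for the Nisnevich topology. Its unit is $\mathbb 1$, and $\mathrm{DM}(k,\Lambda)$ is its category of $\Lambda$-modules.
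- The *geometric* motives are the compact objects of $\mathrm{DM}$. They are dualizable, and every motive is the filtered colimit of the geometric motives mapping to it.
- For a variety $X$ with a closed subvariety $Y$, the motive $M(X,Y)$ is represented by $\mathbb Z_{\mathrm{tr}}(X)/\mathbb Z_{\mathrm{tr}}(Y)$. It is geometric, even for singular varieties [VSF00, chapter 5, Section 4].
- $\omega\colon\mathrm{DM}\to D(\mathbb Z)$ is the covariant Betti realization. It is a colimit-preserving tensor functor, and $\omega M(X,Y)$ computes relative singular homology.

## 1.2 Nori motives and the realization

A triple $(X,Y,n)$ is a *good pair* if $H^*_{\mathrm{sing}}(X,Y;\mathbb Z)$ is free and concentrated in degree $n$. Let $\mathrm{Good}$ be Nori's quiver of twisted good pairs. Its vertices are the tuples $p=(X,Y,n,j)$ with $j\in\mathbb Z$. Its edges come from morphisms of pairs, from boundary maps and from the Künneth isomorphism for $(\mathbb G_m,1)$. It has the representation
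$$T(p)=H^n_{\mathrm{sing}}(X,Y;\mathbb Z(j)).$$

The category $\mathcal{MM}(\Lambda)$ is the 2-colimit, over the finite subquivers $Q$, of the categories of finitely generated modules over $\operatorname{End}(T\otimes\Lambda|_Q)$. See [HM17, Chapters 7–9] and [Har16, Theorem 1.3.8 and Remark 1.10.15]. Pairs that are good over $\mathbb Z$ suffice here, because $\mathbb Z$-cellular filtrations are $\Lambda$-cellular [Har16, Proposition 4.1.4].

Put $R_Q=\operatorname{End}(T|_Q)$ and $\mathcal M=\mathcal M(\mathbb Z)$. Then $\mathcal M$ is the category of representations of the flat affine group scheme $G=\operatorname{Spec}\varinjlim R_Q^\vee$.

**Theorem 1.2.1** (Nori, Harrer, Choudhury–Gallauer)**.** *The functor $\omega$ lifts to a colimit-preserving tensor functor $\rho\colon\mathrm{DM}\to D(\mathcal M)$, which factors through étale motives. The action of $G$ that $\rho$ induces on the singular homology of a pair of varieties is Nori's.*

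See [Har16, Theorem 7.4.17 and Remarks 7.3.2, 7.5.3] and [CG17, Sections 7–9]. The $\infty$-categorical statement is [RT24, Theorem 2.2.2].

For a vertex $p=(X,Y,n,j)$ put
$$e(p)=M(X,Y)^\vee(j)[n].$$
Then $\rho e(p)$ is the Nori motive $T(p)$. For each edge $\alpha\colon p\to q$, the map $T(\alpha)$ is the Betti realization of a morphism $e(p)\to e(q)$.

## 1.3 Change of coefficients

**Lemma 1.3.1.** *For every noetherian ring $\Lambda$, the category $\mathcal{MM}(\Lambda)$ is that of the finitely generated representations of $G_\Lambda$. Hence $\mathcal M(\Lambda)$ is the category of $\Lambda$-modules in $\mathcal M$.*

*Proof.* For a finite subquiver $Q$, let $A_Q$ be the cokernel of
$$\bigoplus_{\alpha\colon p\to q}T(q)^\vee\otimes T(p)\to\bigoplus_pT(p)^\vee\otimes T(p),\qquad \varphi\otimes v\mapsto\varphi T(\alpha)\otimes v-\varphi\otimes T(\alpha)v.$$
Then $\operatorname{End}(T\otimes\Lambda|_Q)=\operatorname{Hom}(A_Q,\Lambda)$. The subalgebra $R_Q\otimes\Lambda$ consists of the homomorphisms that vanish on the torsion of $A_Q$.

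Let $A=\varinjlim A_Q$. Nori's Hopf algebra is $A/A_{\mathrm{tors}}$ for the coefficients $\mathbb Z$ and $A/\ell$ for the coefficients $\mathbb F_\ell$. The main theorem of [CG17] holds for every principal ideal domain. It identifies each of the two algebras, by means of the motives $e(p)$, with $H_0$ of Ayoub's Hopf algebra for the same coefficients. Ayoub's algebra is connective and commutes with derived reduction modulo $\ell$. Thus $A/\ell\to(A/A_{\mathrm{tors}})/\ell$ is bijective for all primes $\ell$, which means that $A_{\mathrm{tors}}$ is divisible.

As $\Lambda$ is noetherian, some integer $N\ge1$ kills its additive torsion. Given $Q$, choose $Q'\supseteq Q$ such that $(A_Q)_{\mathrm{tors}}$ maps into $N\cdot(A_{Q'})_{\mathrm{tors}}$. Then $\operatorname{End}(T\otimes\Lambda|_{Q'})$ restricts into $R_Q\otimes\Lambda$. So the two projective systems of algebras have the same 2-colimit of module categories.

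For the system $R_Q\otimes\Lambda$, this colimit is the category of finitely generated $G_\Lambda$-modules, because a coaction on a finitely presented module is defined at a finite stage. □

**Construction 1.3.2.** Every complex over $\mathcal M$ has a resolution by torsion-free objects. Hence the restriction functor $D(\mathcal M(\Lambda))\to D(\mathcal M)$ has the left adjoint $\Lambda\otimes^L-$. Restriction is conservative and preserves colimits. By the Barr–Beck–Lurie theorem [Lur17, Section 4.7.3], it identifies $D(\mathcal M(\Lambda))$ with the category of $\Lambda$-modules in $D(\mathcal M)$. This is a tensor category, and on $\Lambda$-flat objects its tensor product is the usual one.

Passing to $\Lambda$-modules in Theorem 1.2.1 gives a tensor functor
$$\rho\colon\mathrm{DM}(k,\Lambda)\to D(\mathcal M(\Lambda)).$$
Both $\rho$ and its right adjoint $\rho_*$ commute with forgetting the action of $\Lambda$. The functor $\rho$ sends geometric motives to objects of $D^b(\mathcal{MM}(\Lambda))$ that are perfect over $\Lambda$. Thus $M\mapsto\rho(M^\vee)$ is a tensor functor as in Harrer's theorem, for every noetherian $\Lambda$.

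**Convention 1.3.3.** Until Section 4.2 the ring of coefficients is $\mathbb Z$.

# 2 Skeleta of Geometric Motives

## 2.1 Good motives and affine models

**Definition 2.1.1.** A geometric motive $M$ is

- *connective* if $H_i\omega M=0$ for all $i<0$,
- *good* if $\omega M$ is a free abelian group placed in degree $0$.

A *cover* of a connective geometric motive $M$ is a morphism $E\to M$ from a good motive that is surjective on $H_0\omega$.

Good motives are closed under finite sums, tensor products and duals, and they include the $e(p)$. The fibre of a cover is connective. If $E$ is good, then $\rho E$ is an object of $\mathcal{MM}(\mathbb Z)$.

**Lemma 2.1.2.** *For every geometric motive $M$, some Tate twist of $M\oplus M[1]$ is represented by a bounded complex of finite correspondences between smooth affine varieties.*

*Proof.* We may assume that $M$ is effective. Let $\mathcal P$ be the derived category of presheaves with transfers on smooth affine varieties. Smooth varieties have affine open covers with affine intersections. So $\mathrm{DM}^{\mathrm{eff}}$ is the category of homotopy invariant objects of $\mathcal P$ that satisfy Nisnevich descent (cf. [CG17, Section 7]).

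On smooth affine varieties, Nisnevich descent is equivalent to excision for Nisnevich squares of affine varieties [AHW17, Proposition 2.3.2 and Theorem 3.2.5]. Hence $\mathrm{DM}^{\mathrm{eff}}$ is the quotient of $\mathcal P$ by the localizing subcategory generated by a set of objects of $K^b(\mathrm{SmCor}^{\mathrm{aff}})$.

By [Nee92, Theorem 2.1], a Verdier quotient of $K^b(\mathrm{SmCor}^{\mathrm{aff}})$ is therefore a dense full triangulated subcategory of $\mathrm{DM}^{\mathrm{eff}}_{\mathrm{gm}}$. So $M$ is the image of a projector $\pi$ on an object of this subcategory. The cone of $1-\pi$ is $M\oplus M[1]$. □

## 2.2 The skeleton filtration

We use the following form of Nori's Basic Lemma [Har16, Lemma 4.3.9]. Let $X$ be an affine variety with an increasing sequence of closed subsets $Z^b$ of dimension at most $b$. Then $X$ has a finite filtration by closed subsets $X^b\supseteq Z^b$ of dimension at most $b$ such that every $(X^b,X^{b-1},b)$ is a good pair. Here $X^b=\emptyset$ for $b<0$.

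**Proposition 2.2.1.** *Let $M$ be a connective geometric motive. There is a finite sequence $M_0\to M_1\to\dots\to M_r=M\oplus M[1]$ such that:*

*(a) $M_0$ is good and $M_0\to M$ is a cover.*

*(b) $\operatorname{Cone}(M_{n-1}\to M_n)[-n]$ is good for $n\ge1$.*

*(c) There is a morphism $M_0\to P$ whose Betti realization is split injective, where $P^\vee$ is a finite sum of motives $e(p)$.*

*Proof.* The assertions are invariant under twisting. So we may assume that $M\oplus M[1]$ is a complex $(X_\bullet,d)$ as in Lemma 2.1.2.

For a closed subset $Z\subseteq X_a$, let $d(Z)$ be the closure of the projection of $\operatorname{supp}(d)\cap(Z\times X_{a-1})$ to $X_{a-1}$. The support of $d$ is finite over $X_a$, so $\dim d(Z)\le\dim Z$. Moreover $d$ maps $\mathbb Z_{\mathrm{tr}}(Z)$ into $\mathbb Z_{\mathrm{tr}}(d(Z))$.

By descending induction on $a$, the Basic Lemma gives filtrations $X_a^\bullet$ with $d(X_a^b)\subseteq X_{a-1}^b$. For $n\in\mathbb Z$, let $M_n$ be the subcomplex that has $\mathbb Z_{\mathrm{tr}}(X_a^{n-a})$ in degree $a$. The differential vanishes on $M_n/M_{n-1}$, so
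$$P_n:=M_n/M_{n-1}=\bigoplus_aM(X_a^{n-a},X_a^{n-a-1})[a].$$
Thus $P_n[-n]$ is good, which proves (b).

It follows that $\omega M_0$ has no homology in positive degrees. It also follows that $H_i\omega M_0\to H_i\omega(M\oplus M[1])$ is bijective for $i<0$ and surjective for $i=0$. Since $M$ is connective, $\omega M_0$ is concentrated in degree $0$.

In that degree it is the kernel of the map $H_0\omega P_0\to H_{-1}\omega P_{-1}$ between free abelian groups. Hence it is a direct summand of $\omega P_0$. This proves (a), and (c) with $P=P_0$. □

# 3 Yoga of Good Motives

## 3.1 Kernels are images

**Definition 3.1.1.** Let $E$ be good. A subgroup of $\omega E$ is *algebraic* if it is the image of $\omega g$ for some morphism $g\colon P\to E$ with $P$ good.

Finite sums of algebraic subgroups are algebraic. So are their images under morphisms of good motives.

**Lemma 3.1.2** (Division)**.** *Let $g\colon P\to E$ be a morphism of good motives such that $\omega g$ is divisible by an integer $d\ge1$. Then there are morphisms of good motives $u\colon P'\to P$ and $g'\colon P'\to E$ such that $\omega u$ is bijective and $gu=dg'$.*

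*Proof.* By the norm residue theorem [Voe11], the map
$$H^i(X,\mathbb Z/d(q))\to H^i_{\text{ét}}(X,\mu_d^{\otimes q})$$
is bijective for smooth $X$ and $i\le q$. By cancellation and the five lemma, the corresponding map for a fixed geometric motive $N$ and a fixed $i$ is bijective for all large $q$.

Take $N=P\otimes E^\vee$ and $i=0$. Since $N$ is good, the comparison of étale with singular cohomology identifies the target with the Galois invariants of $(\omega N)^\vee\otimes\mu_d^{\otimes q}$. So for large $q$, a morphism $P\to(E/d)(q)$ vanishes if its Betti realization does.

Choose such a $q$ that is also divisible by the order of $(\mathbb Z/d)^\times$. Then $\mu_d^{\otimes q}$ is constant. A generator of $H^0(k,\mathbb Z/d(q))\cong\mathbb Z/d$ gives a morphism $\tau\colon E/d\to(E/d)(q)$ such that $\omega\tau$ is invertible. The fibre $\Phi$ of $\tau$ is geometric, and $\omega\Phi=0$.

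Let $\bar g\colon P\to E/d$ be the reduction of $g$. Then $\omega\bar g=0$, so $\tau\bar g=0$, and $\bar g$ factors through a morphism $P\to\Phi$. Let $u\colon P'\to P$ be the fibre of this morphism. Then $\omega u$ is invertible, so $P'$ is good. Finally $\bar gu=0$, so $gu$ is divisible by $d$. □

**Proposition 3.1.3** (Cramer's rule)**.** *Let $f\colon E\to E'$ be a morphism of good motives. Then the kernel of $\omega f$ is algebraic. More generally, preimages of algebraic subgroups under $\omega f$ are algebraic.*

*Proof.* Let $K$ be the kernel and $r$ the rank of $\omega f$. Put
$$P=E^{\otimes(r+1)}\otimes(E'^\vee)^{\otimes r}.$$
From $f$, the evaluation $E'^\vee\otimes E'\to\mathbb 1$ and permutations of the factors we build a morphism $g\colon P\to E$ with Betti realization
$$v_0\otimes\dots\otimes v_r\otimes\varphi_1\otimes\dots\otimes\varphi_r\;\mapsto\;\sum_{\sigma}\operatorname{sgn}(\sigma)\,\varphi_1(fv_{\sigma(1)})\cdots\varphi_r(fv_{\sigma(r)})\,v_{\sigma(0)}.$$
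Here $\sigma$ runs over the permutations of $\{0,\dots,r\}$.

Choose bases $(b_i)$ of $\omega E$ and $(b_i')$ of $\omega E'$ such that $fb_i=d_ib_i'$ with $d_i\ge1$ for $i\le r$, and $fb_i=0$ for $i>r$. Put $d=d_1\cdots d_r$, and evaluate the formula on basis vectors. The result is zero unless, up to order,

- the $v_i$ are $b_1,\dots,b_r,b_s$ for some $s>r$, and
- the $\varphi_i$ are dual to $b'_1,\dots,b'_r$.

In that case the result is $\pm db_s$. So the image of $\omega g$ is $dK$. By Lemma 3.1.2 we can write $gu=dg'$ with $\omega u$ bijective. Then $\omega g'$ has image $K$.

For the second assertion, let $h\colon P'\to E'$ be a morphism of good motives. The preimage of the image of $\omega h$ is the projection to $\omega E$ of the kernel of $\omega(f,-h)$. □

**Remark 3.1.4.** We do not claim that $fg'=0$ in $\mathrm{DM}$. The proof shows only that $fg'$ is homologically trivial.

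## 3.2 Nori submotives are algebraic

**Theorem 3.2.1.**

*(a) Every object of $\mathcal{MM}(\mathbb Z)$ is a quotient of $\rho E$ for some good motive $E$.*

*(b) If $E$ is good, then every Nori submotive of $\rho E$ is an algebraic subgroup of $\omega E$.*

*Proof.* Let $Q$ be a finite subquiver of $\mathrm{Good}$. Regard each $T(p)^\vee$ as a plain lattice, and form the good motives
$$B=\bigoplus_{p\in Q}e(p)\otimes T(p)^\vee,\qquad B'=\bigoplus_{\alpha\colon p\to q}e(q)\otimes T(p)^\vee.$$
The algebra $R_Q$ is the kernel of the map
$$\omega B\to\omega B',\qquad (r_p)_p\mapsto\big(T(\alpha)r_p-r_qT(\alpha)\big)_\alpha.$$
This map is the Betti realization of a morphism $B\to B'$. Indeed, its first term comes from the morphisms $e(p)\to e(q)$, and its second term comes from maps between the lattices. So $R_Q\subseteq\omega B$ is algebraic by Proposition 3.1.3.

As a submotive of $\rho B$, the group $R_Q$ is the left regular $R_Q$-module. Every Nori motive is a quotient of some $R_Q^m$. This proves (a).

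For (b), suppose first that $E=\bigoplus_ie(p_i)$. A submotive $V$ of $\rho E$ is an $R_Q$-submodule for some $Q$ containing the $p_i$. For $v\in V$, the map $R_Q\to\omega E$, $r\mapsto rv$, is the restriction of the Betti realization of a morphism $B\to E$. This morphism evaluates the lattices $T(p_i)^\vee$ on the components of $v$. So $R_Qv$ is algebraic. The group $V$ is a finite sum of such subgroups, hence algebraic.

For general $E$, apply Proposition 2.2.1 to $E^\vee$ and dualize. This gives morphisms of good motives
$$E\xrightarrow{a}M_0^\vee\xleftarrow{b}P^\vee,$$
where $\omega a$ is injective, $\omega b$ is surjective and $P^\vee$ is a sum of motives $e(p)$. Let $V\subseteq\rho E$ be a submotive. Then $b^{-1}(aV)$ is algebraic by the first case. Hence so is its image $aV$, and by Proposition 3.1.3 so is $V=a^{-1}(aV)$. □

**Corollary 3.2.2.** *Let $z\colon Z\to\rho E$ be a morphism in $\mathcal{MM}(\mathbb Z)$ with $E$ good. There are a morphism $g\colon E'\to E$ of good motives and an epimorphism $\rho E'\to Z$ whose composite with $z$ is $\rho g$.*

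*Proof.* Choose an epimorphism $q\colon\rho E_1\to Z$ with $E_1$ good. The graph of $zq$ is a submotive of $\rho(E_1\oplus E)$. So it is the image of some morphism $(u,g)\colon E'\to E_1\oplus E$ of good motives. Take the epimorphism $q\circ\rho u$. □

# 4 Embedding between Motives

In this section the letter $E$, with or without decorations, always denotes a good motive.

## 4.1 The t-structure

**Definition 4.1.1.** Let $\mathrm{DM}_{\ge0}$ be the smallest full subcategory of $\mathrm{DM}$ that contains the good motives and is closed under colimits and extensions.

By [Lur17, Proposition 1.4.4.11] it defines a t-structure. A motive $F$ lies in $\mathrm{DM}_{\le0}$ if and only if $\operatorname{Hom}(E[i],F)=0$ for all $E$ and all $i>0$. We write $\mathcal H$ for the heart.

The generators are compact, so $\pi_0$ commutes with filtered colimits. The subcategory $\mathrm{DM}_{\ge0}$ is closed under tensor products, and $\omega$ and $\rho$ are right t-exact.

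**Lemma 4.1.2.** *The following are equivalent for $F\in\mathrm{DM}$:*

*(a) $F\in\mathrm{DM}_{\ge0}$.*

*(b) Every morphism from a geometric motive to $F$ factors through a connective geometric motive.*

*(c) $F$ is a filtered colimit of connective geometric motives.*

*Proof.* Compactness shows that (c) implies (b). If (b) holds, the connective motives are cofinal among the geometric motives over $F$, which gives (c). By Proposition 2.2.1, connective geometric motives lie in $\mathrm{DM}_{\ge0}$. So (c) implies (a).

The class of motives satisfying (b) contains the good motives and is closed under direct sums and under $[1]$. To see that (a) implies (b), it remains to show that this class is closed under extensions.

Let $F'\to F\to F''$ be a triangle whose outer terms satisfy (b). Let $M\to F$ be a morphism from a geometric motive. Its composite to $F''$ factors through a connective geometric motive $M''$. After pulling back the triangle, we may assume that $F''=M''$.

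Write $F'=\varinjlim M'_\beta$ as in (c). The boundary morphism $M''\to F'[1]$ factors through some $M'_\beta[1]$. Hence $F$ is a filtered colimit of extensions of $M''$ by motives $M'_\gamma$, and these extensions are connective. □

**Lemma 4.1.3.**

*(a) If $F\in\mathrm{DM}_{\ge0}$, then every finite subset of $H_0\omega F$ lifts along some morphism $E\to F$.*

*(b) Covers induce epimorphisms on $\pi_0$. Every object of $\mathcal H$ is a quotient of a direct sum of objects $\pi_0E$.*

*(c) Let $F'\to F$ be a morphism with fibre in $\mathrm{DM}_{\ge0}$. Then every morphism $E\to F$ lifts to $F'$ after composition with a cover of $E$.*

*Proof.* Part (a) follows from Lemma 4.1.2 (c) and the existence of covers.

The fibre of a cover lies in $\mathrm{DM}_{\ge0}$, which gives the first half of (b). The second half follows from the first and from Lemma 4.1.2 (c).

For (c), the motive $F'\times_FE$ lies in $\mathrm{DM}_{\ge0}$, and its $H_0\omega$ maps onto $\omega E$. Now apply (a). □

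**Lemma 4.1.4.** *Let $F\in\mathcal H$, and let $x\colon E\to F$ satisfy $H_0\omega(x)=0$. Then $xu=yh$ for some cover $u\colon E'\to E$, some homologically trivial $h\colon E'\to E_1$ and some $y\colon E_1\to F$.*

*Proof.* By Lemma 4.1.2, the morphism $x$ factors as $E\to M\to F$ with $M$ connective and geometric. We may choose $M$ such that $\omega E\to H_0\omega M$ is zero.

Choose a cover $E_1\to M$ and a cover $E_2$ of its fibre. We get morphisms $\delta\colon E_2\to E_1$ and $y\colon E_1\to F$ with $y\delta=0$, and an exact sequence
$$\omega E_2\to\omega E_1\to H_0\omega M.$$
After replacing $E$ by a cover, $E\to M$ lifts to a morphism $a\colon E\to E_1$. Then $x=ya$, and the image of $\omega a$ lies in that of $\omega\delta$.

So the kernel of $\omega(a,-\delta)\colon\omega E\oplus\omega E_2\to\omega E_1$ projects onto $\omega E$. By Proposition 3.1.3 it is the image of some $(u,b)\colon E'\to E\oplus E_2$. Then $u$ is a cover, $h=au-\delta b$ is homologically trivial, and $yh=xu$. □

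**Lemma 4.1.5** (Nakayama)**.** *Let $F\in\mathcal H$ be a quotient of some $\pi_0E$. If an integer $d\ge1$ kills $H_0\omega F$, then it kills $F$.*

*Proof.* The fibre of the given morphism $x\colon E\to F$ lies in $\mathrm{DM}_{\ge0}$. By Lemma 4.1.3 (a), there is a $g\colon E'\to E$ such that $xg=0$ and the image of $\omega g$ contains $d\cdot\omega E$. By Proposition 3.1.3 we may assume that this image equals $d\cdot\omega E$.

Lemma 3.1.2 gives $gu=dg'$, where $g'$ is a cover of $E$. Thus $(dx)g'=0$, and $dx=0$ by Lemma 4.1.3 (b). □

## 4.2 Proof of the main theorem

The motives $E\otimes\Lambda$ generate a t-structure on $\mathrm{DM}(k,\Lambda)$ for which the forgetful functor to $\mathrm{DM}$ is t-exact. Its heart $\mathcal H(\Lambda)$ is the category of $\Lambda$-modules in $\mathcal H$.

**Theorem 4.2.1.** *Let $\Lambda$ be a noetherian ring. The tensor functor $\rho$ of Construction 1.3.2 has the following properties.*

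*(a) The functor $\rho_*$ restricts to an exact and fully faithful functor $\iota\colon\mathcal M(\Lambda)\to\mathcal H(\Lambda)$, and $H_0\rho\circ\iota\cong\mathrm{id}$.*

*(b) An object $F\in\mathcal H(\Lambda)$ lies in the essential image of $\iota$ if and only if $xh=0$ for every homologically trivial $h\colon E'\to E$ and every $x\colon E\to F$. This image is closed under subobjects and quotients. Moreover, the unit $\eta\colon F\to\iota H_0\rho F$ is an epimorphism for every $F\in\mathcal H(\Lambda)$.*

*(c) There are natural isomorphisms $\pi_0(\iota V\otimes_\Lambda\iota W)\cong\iota(V\otimes_\Lambda W)$.*

*(d) If $\Lambda$ is $\mathbb Z$ or $\mathbb Q$, then every simple object of $\mathcal H(\Lambda)$ lies in $\iota(\mathcal{MM}(\Lambda))$.*

*Proof.* The functors $\rho$ and $\rho_*$, the unit and the counit are compatible with forgetting the action of $\Lambda$. So in (a) and (b) we may assume that $\Lambda=\mathbb Z$.

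(a) Let $V\in\mathcal M$. For $i>0$ we have $\operatorname{Hom}(E[i],\rho_*V)=\operatorname{Hom}(\rho E[i],V)=0$. Hence $\rho_*V\in\mathrm{DM}_{\le0}$.

Next we check condition (b) of Lemma 4.1.2 for $\rho_*V$. Let $M$ be geometric and let $\xi\colon\rho M\to V$ be a morphism. Suppose that the lowest nonzero homology of $\omega M$ lies in degree $-n<0$. Choose a cover $E\to M[n]$. The composite
$$\rho E\to\rho M[n]\to V[n]$$
is a Yoneda extension class of positive degree. It is therefore killed by an epimorphism $Z\to\rho E$, and we may take $Z$ finitely generated. By Corollary 3.2.2 it is killed by a cover $E'\to E$.

So $\xi$ extends to $\rho M'$, where $M'$ is the cone of $E'[-n]\to M$. The homology of $\omega M'$ lies in degrees greater than $-n$. After at most $n$ such steps we reach a connective motive. Thus $\iota V:=\rho_*V$ lies in $\mathcal H$. Since $\rho_*$ is triangulated, $\iota$ is exact.

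Consider the counit $\varepsilon\colon H_0\rho\iota V\to V$. By Theorem 3.2.1 (a), every element of $V$ lies in the image of a morphism $\rho E\to V$. Such a morphism factors through $\varepsilon$ by adjunction. So $\varepsilon$ is surjective.

Let $s$ lie in the kernel of $\varepsilon$. By Lemma 4.1.3 (a), $s$ is the image of an element $t\in\omega E$ under some $x\colon E\to\iota V$. Then $t$ lies in the kernel of the adjoint morphism $\rho E\to V$. By Theorem 3.2.1 (b), this kernel is the image of $\omega g$ for some $g\colon E'\to E$. The adjoint of $xg$ is zero. So $xg=0$, and therefore $s=0$.

Thus $\varepsilon$ is an isomorphism. Since $\rho\iota V$ has no homology in negative degrees, we get
$$\operatorname{Hom}(\iota V,\iota W)=\operatorname{Hom}(\rho\iota V,W)=\operatorname{Hom}(H_0\rho\iota V,W)=\operatorname{Hom}(V,W).$$

(b) Let $F\in\mathcal H$ and $V=H_0\rho F$. We first show that $\eta$ is an epimorphism. Take any $z\colon E\to\iota V$. By Lemma 4.1.3 (a), there is a $y\colon E_1\to F$ such that the image of $\rho E_1$ in $V$ contains that of $\rho E$.

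The fibre product $\rho E\times_V\rho E_1$ is a submotive of $\rho(E\oplus E_1)$. By Theorem 3.2.1 (b) it is the image of some $(u,a)\colon E'\to E\oplus E_1$. Then $u$ is a cover and $zu=\eta ya$. By Lemma 4.1.3 (b), $\eta$ is an epimorphism.

A homologically trivial $h$ satisfies $\rho h=0$. So every object in the image of $\iota$ satisfies the stated condition, by adjunction.

Conversely, let $F$ satisfy the condition, and let $x\colon E\to F$ factor through the kernel of $\eta$. Then $H_0\omega(x)=0$. Lemma 4.1.4 gives $xu=yh=0$ for a cover $u$, so $x=0$. Hence $\eta$ is an isomorphism.

The condition passes to subobjects. As $\iota$ is exact and fully faithful, its image is then also closed under quotients.

(c) Since $E$ is dualizable, $\iota V\otimes E\cong\iota(V\otimes\rho E)$. By Lemma 4.1.3 (b), the object $\pi_0(\iota V\otimes_\Lambda\iota W)$ is a quotient of a direct sum of such objects. The condition in (b) passes to direct sums, because good motives are compact. So this object lies in the image of $\iota$. Finally, $H_0\rho$ sends it to $V\otimes_\Lambda W$.

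(d) Let $F$ be simple. Choose a nonzero morphism $\pi_0E\to F$ in $\mathcal H$, with image $F_0$. Then $F=F_0\otimes\Lambda$.

Suppose that $H_0\omega F=0$. The group $H_0\omega F_0$ is finitely generated, so it is killed by an integer that is invertible in $\Lambda$. Lemma 4.1.5 then gives $F=0$, a contradiction.

So $\eta$ is an epimorphism onto a nonzero object, and hence an isomorphism. Simple objects of $\mathcal M(\Lambda)$ are finitely generated, which finishes the proof. □

**Corollary 4.2.2.** *The semisimple objects of finite length in $\mathcal H(\mathbb Q)$ form a category equivalent to André's pure motives.*

*Proof.* By Theorem 4.2.1 they are the semisimple Nori motives. These are André's motives by [Ara13, Theorem 6.4.1]. □

# 5 Consequences

## 5.1 A presentation of derived Nori motives

The functor $E\mapsto\rho E\otimes\Lambda$ identifies the category $\mathcal E(\Lambda)$ of Section 0.1 with a subcategory of $\mathcal{MM}(\Lambda)$, which is not known to be full.

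**Theorem 5.1.1.** *For every noetherian ring $\Lambda$, the functor*
$$K^-(\mathcal E(\Lambda))/\{\text{complexes with acyclic Betti realization}\}\to D^-(\mathcal{MM}(\Lambda))$$
*is an equivalence of triangulated tensor categories.*

*Proof.* We first extend Corollary 3.2.2 to $\Lambda$. Let $z\colon Z\to\rho E\otimes\Lambda$ be a morphism in $\mathcal{MM}(\Lambda)$. Choose a finitely generated $G$-submodule $Z_0\subseteq Z$ that generates $Z$ over $\Lambda$. It maps into $\rho E\otimes L$ for some finitely generated subgroup $L\subseteq\Lambda$.

Choose a surjection $\mathbb Z^m\to L$ and apply Corollary 3.2.2 to the projection
$$Z_0\times_{\rho E\otimes L}\rho E^m\to\rho E^m.$$
We obtain an epimorphism $\rho E'\otimes\Lambda\to Z$ whose composite with $z$ lies in $\mathcal E(\Lambda)$.

Now let $\psi\colon V_\bullet\to B_\bullet$ be a chain map, where $V_\bullet$ is a complex over $\mathcal{MM}(\Lambda)$ and $B_\bullet$ is a complex over $\mathcal E(\Lambda)$, both zero in low degrees. We claim that there are a complex $P_\bullet$ over $\mathcal E(\Lambda)$ and a quasi-isomorphism $\varphi\colon P_\bullet\to V_\bullet$ such that $\psi\varphi$ is a chain map over $\mathcal E(\Lambda)$.

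Suppose that $P_\bullet$ and $\varphi$ are defined in degrees below $n$. Put
$$Z_n=\{(v,p)\in V_n\oplus P_{n-1}\mid dv=\varphi p,\ dp=0\}.$$
By the first part, there is an epimorphism $P_n\to Z_n$ from an object of $\mathcal E(\Lambda)$ whose composite with $Z_n\to B_n\oplus P_{n-1}$ lies in $\mathcal E(\Lambda)$. This defines $d$ and $\varphi$ in degree $n$ and makes the cone of $\varphi$ exact there. The claim follows.

The case $B_\bullet=0$ shows that our functor is essentially surjective. Given a roof $B'_\bullet\leftarrow V_\bullet\to B''_\bullet$, apply the claim to $B_\bullet=B'_\bullet\oplus B''_\bullet$. This shows that the functor is full. By construction it kills no nonzero object, and a full triangulated functor with this property is faithful.

Finally, the objects $\rho E\otimes\Lambda$ are flat over $\Lambda$, so tensor products are preserved. □

## 5.2 Motivic sheaves

Let $\mathcal N=\rho_*\mathbb Z$ be formed over the base field $\mathbb Q$. It is a commutative algebra in $\mathrm{DM}(\mathbb Q,\mathbb Z)$, and its étale sheafification is the Nori algebra of [RT24].

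Let $X$ be of finite type over $k$ and let $\Lambda$ be $\mathbb Z$ or $\mathbb Q$. The category $\mathrm{DM}(\mathbb Q,\mathbb Z)$ acts on $\mathrm{DM}^{\text{ét}}(X,\Lambda)$ by pullback and tensor product. We use the following facts from [Tub23] and [RT24].

- The derived Nori motives over $X$ form the thick subcategory $\mathrm{DN}_{\mathrm{gm}}(X,\Lambda)$ of $\mathcal N$-modules in $\mathrm{DM}^{\text{ét}}(X,\Lambda)$ that is generated by the $\mathcal N\otimes M$ with $M$ geometric.
- The Nori realization is $\mathcal N\otimes-$. Its right adjoint forgets the module structure.
- The category $\mathrm{DN}_{\mathrm{gm}}(X,\Lambda)$ has two bounded t-structures, the ordinary and the perverse one. For each of them, the connective objects are defined by lower bounds on the homological degrees of their stalks.

In particular, tensoring with a good motive preserves connective objects.

**Theorem 5.2.1.** *The forgetful functor $\mathrm{DN}_{\mathrm{gm}}(X,\Lambda)\to\mathrm{DM}^{\text{ét}}(X,\Lambda)$ is fully faithful on the ordinary heart and on the perverse heart. For $V$ and $W$ in the same heart, it is injective on $\operatorname{Hom}(V,W[1])$.*

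*Proof.* By Theorem 4.2.1, $\mathcal N$ lies in $\mathcal H$ and is a quotient of $\pi_0\mathbb 1$. So the cone of $\mathbb 1\to\mathcal N$ lies in $\mathrm{DM}_{\ge1}$. Let $J$ be the fibre of the multiplication $\mathcal N\otimes\mathcal N\to\mathcal N$. The unit gives a section of the multiplication, so
$$J\cong\mathcal N\otimes\operatorname{Cone}(\mathbb 1\to\mathcal N)\in\mathrm{DM}_{\ge1}.$$
By the bar construction, the bimodule $J$ is therefore a colimit of free bimodules $\mathcal N\otimes A\otimes\mathcal N$ with $A\in\mathrm{DM}_{\ge1}$.

Fix $W$ in one of the two hearts. For every $\mathcal N$-module $V$ there is a fibre sequence of mapping spectra
$$\operatorname{map}_{\mathcal N}(V,W)\to\operatorname{map}(V,W)\to\operatorname{map}_{\mathcal N}(J\otimes_{\mathcal N}V,W).\tag{5.1}$$
Its third term is a limit of spectra $\operatorname{map}(A\otimes V,W)$ with $A\in\mathrm{DM}_{\ge1}$.

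Call a spectrum *$t$-truncated* if its homotopy groups vanish in degrees above $t$. Say that $V$ *has level $t$* if $\operatorname{map}(E\otimes V,W)$ is $t$-truncated for every good $E$. In this case $\operatorname{map}(A\otimes V,W)$ is $t$-truncated for all $A\in\mathrm{DM}_{\ge0}$, and $(t-1)$-truncated for all $A\in\mathrm{DM}_{\ge1}$.

Every $V\in\mathrm{DN}_{\mathrm{gm}}(X,\Lambda)$ has some level. It suffices to check this for $V=\mathcal N\otimes M$ with $M$ geometric. By boundedness, $V[t]$ is connective for some $t$. Then
$$\operatorname{map}(E\otimes M,W)=\operatorname{map}_{\mathcal N}(E\otimes V,W)$$
is $t$-truncated for all good $E$. Since $E\otimes\mathcal N\in\mathrm{DM}_{\ge0}$, the same holds for $\operatorname{map}(E\otimes\mathcal N\otimes M,W)$.

Now let $V$ lie in the heart and have level $t\ge1$. Apply (5.1) to $E\otimes V$. The first term is $0$-truncated and the third is $(t-1)$-truncated. So $V$ has level $t-1$, and by induction it has level $0$.

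The third term of (5.1) is then $(-1)$-truncated. Hence the first map is bijective on $\pi_0$ and injective on $\pi_{-1}$. □

## 5.3 Extensions

We return to the field $k$. For $V,W\in\mathcal M(\Lambda)$, Theorem 4.2.1 gives a triangle $\tau_{\ge1}\rho\iota V\to\rho\iota V\to V$. It yields an exact sequence
$$0\to\operatorname{Ext}^1(V,W)\to\operatorname{Hom}(\iota V,\iota W[1])\to\operatorname{Hom}(H_1\rho\iota V,W)\to\operatorname{Ext}^2(V,W)\to\operatorname{Hom}(\iota V,\iota W[2]).\tag{5.2}$$

**Proposition 5.3.1.** *Let $V,W\in\mathcal{MM}(\mathbb Q)$. Assume that $V$ has weights $\ge w$ and that $W$ has weights $\le w-2$. Then*
$$\operatorname{Ext}^n(V,W)\to\operatorname{Hom}_{\mathrm{DM}(k,\mathbb Q)}(\iota V,\iota W[n])$$
*is bijective for $n=1$ and injective for $n=2$.*

*Proof.* By (5.2) it suffices to show that $H_1\rho\iota V$ has weights $\ge w-1$.

Rational Nori motives have a weight filtration with semisimple graded pieces [HM17, Section 10.2]. Hence $\operatorname{Ext}^n(A,B)=0$ if $A$ and $B$ are pure of weights $a$ and $b$ with $b>a-n$. If $P$ is a Chow motive, then $H_i\rho(P[s])$ is pure of weight $s-i$. It follows that $\operatorname{Hom}(\rho P[s],V)=0$ for $s<w$.

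By the Chow weight structure [Bon10, Section 6.5], every geometric motive $M$ sits in a triangle $M'\to M\to M''$ of the following kind. The motive $M'$ is built by extensions and summands from objects $P[s]$ with $s<w$, and $M''$ is built in the same way from those with $s\ge w$.

So every morphism $M\to\iota V$ factors through $M''$, and $H_1\rho M''$ has weights $\ge w-1$. The object $H_1\rho\iota V$ is the sum of the images of these. □

**Remark 5.3.3.** We have not been able to show that $\iota$ is bijective on all extension groups in $\mathcal M(\mathbb Q)$. The regular representation of $G_{\mathbb Q}$ is injective, and applied to it this statement would say that Ayoub's motivic Hopf algebra is concentrated in degree $0$. That is a conjecture of [Ayo14, Section 2.4].
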